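# Global well-posedness and relaxation to equilibrium for the Boltzmann–Fermi–Dirac equation with large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spatially inhomogeneous Boltzmann equation for fermions on $\mathbb T^3\times\mathbb R^3$. The datum is any measurable $0\le f_0\le1$ that decays rapidly in velocity. We prove global existence and uniqueness for cutoff soft potentials with $-2<\gamma<-\frac12$, and for the weak-coupling kernel. For these soft potentials we prove that the solution converges to global equilibrium faster than any power of time. No smallness, regularity, positivity or temperature condition is imposed, and no bound on the solution is assumed. One ingredient is a quantitative form of Lu's classification of equilibria. It also removes the high-temperature condition from the spatially homogeneous convergence theorem for hard potentials.

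## 1. Introduction

### 1.1 Setting

On $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ consider
$$\partial_tf+v\cdot\nabla_xf=Q(f):=(1-f)I[f]-fJ[f],\tag{1.1}$$
where
$$I[f]=\iint Bf'f'_*(1-f_*)\,d\sigma dv_*,\qquad J[f]=\iint Bf_*(1-f')(1-f'_*)\,d\sigma dv_*.$$
Here $z=v-v_*$, the outgoing velocities are $v',v'_*=\frac12(v+v_*\pm|z|\sigma)$, and $\cos\theta=\sigma\cdot z/|z|$. Throughout, $b=b(\cos\theta)$ is bounded and positive a.e. Without loss of generality it is even. We treat two classes of kernels.

* **(S)** *Soft potentials:* $B=|z|^\gamma b$ with $-2<\gamma<-\frac12$.
* **(W)** *Weak coupling* [3]: $B=|z|\big(\hat\Phi(v'-v)-\hat\Phi(v'_*-v)\big)^2$, with $\hat\Phi$ real and radial and $|\hat\Phi(\xi)|\le C\langle\xi\rangle^{-2}$. This includes the screened Coulomb potential and all radial Schwartz potentials. In this case we put $\gamma=-1$.

A *solution* is a function $0\le f\le1$ in $L^\infty_tL^1_{x,v}$ that is absolutely continuous, with derivative $Q(f)$, along almost every characteristic. We write $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\|f\|_{(q)}=\|\langle v\rangle^qf\|_\infty$.

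The following notation makes sense in any velocity dimension $d\ge2$. Let $\psi=(1,v,|v|^2)$ and $U_f=\int f\psi\,dv$. The Fermi–Dirac distributions are the integrable functions $M=(1+e^{-\lambda\cdot\psi})^{-1}$. The map $\lambda\mapsto U_M$ is a gradient with positive definite Jacobian on a half-space. It is therefore a diffeomorphism onto an open set $\mathcal U$. If $U_f\in\mathcal U$, we denote by $M_f$ the Fermi–Dirac distribution with the same moments as $f$. Put
$$H(f|M)=\int\Big(f\log\frac fM+(1-f)\log\frac{1-f}{1-M}\Big)dv,$$
$$A^+=f'f'_*(1-f)(1-f_*),\qquad A^-=ff_*(1-f')(1-f'_*),\qquad Y=\sqrt{A^+}-\sqrt{A^-}.$$
The entropy production satisfies
$$D(f)=\tfrac14\iiint B\,(A^+-A^-)\log\frac{A^+}{A^-}\ \ge\ \iiint BY^2 .$$

We use two results of Lu [18, Theorem 1.1 and Lemmas 2.2–2.3]. Let $0\le f\le1$ be nonzero, with finite mass and energy.

* **(L1)** If $Y=0$ a.e., then $f$ is a Fermi–Dirac distribution or the indicator of a ball.
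* **(L2)** Either $U_f\in\mathcal U$, or $f$ is the indicator of a ball.

The classification identifies the possible final states of the gas. We ask whether an arbitrary initial state has a well-defined evolution, and whether that evolution reaches the predicted final state.

### 1.2 Previous results

*The inhomogeneous equation.* Dolbeault [9] proved large-data existence and uniqueness for $B\in L^1(\mathbb R^3\times\mathbb S^2)$. This excludes both (S) and (W). For non-integrable kernels, Lions [15] and Lu [17] constructed weak solutions, without uniqueness. Global uniqueness results for such kernels require closeness to equilibrium or vacuum in some norm; see for example [14, 20]. For the related Landau–Fermi–Dirac diffusion equation, Golding and Henderson [10] recently obtained global smooth solutions.

For the classical Boltzmann equation, Desvillettes and Villani [8] proved relaxation at rate $O(t^{-\infty})$ conditionally on uniform bounds for the solution. The recent low-regularity results [11, 13] are also conditional.

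*The homogeneous equation.* Following [16], Lu and Wennberg [19] proved strong convergence for hard potentials under a high-temperature condition. Borsoni [5] transferred entropy inequalities such as Villani's [21] to fermions under the non-saturation hypothesis $1-f\ge\kappa_0>0$. Borsoni and Lods [6] obtained an algebraic rate when the quantum parameter is small.

### 1.3 New results

**Theorem 1 (global well-posedness).** *Assume (S) or (W). Let $0\le f_0\le1$ and $\|f_0\|_{(q)}<\infty$ for all $q$. Then (1.1) has a global solution for which every $\|f(t)\|_{(q)}$ is locally bounded in time. It conserves mass, momentum and energy. It is the only solution with datum $f_0$ such that $\|f(t)\|_{L^1}\le\|f_0\|_{L^1}$.*

If $f_0$ is zero, or is the $x$-independent indicator of a ball, the solution is stationary. Otherwise, (L2) applied to $\int f_0\,dx$ shows that $\bar U=\int U_{f_0}\,dx\in\mathcal U$.

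**Theorem 2 (unconditional relaxation).** *Assume (S). Let $f_0$ be as in Theorem 1, excluding the two stationary cases just described. Let $M$ be the Fermi–Dirac distribution with moments $\bar U$. For all $N,q\ge0$ and $1\le p<\infty$,*
$$\int_{\mathbb T^3}H(f(t)|M)\,dx+\|\langle v\rangle^q(f(t)-M)\|_{L^p_{x,v}}\le C_{N,q,p}(1+t)^{-N}.$$

**Theorem 3 (Cercignani-type inequality at every positive temperature).** *Let $d\ge2$ and let $\mathcal K\subset\mathcal U$ be compact. There is $C=C(d,b,\mathcal K)$ such that every measurable $f:\mathbb R^d\to[0,1]$ with $U_f\in\mathcal K$ satisfies*
$$H(f|M_f)\le C\,\mathcal D(f),\qquad \mathcal D(f):=\iiint|z|^2\,b\,Y^2\,d\sigma dv_*dv .$$

**Corollary 4.** *Let $d=3$ and $B=|z|^\gamma b$ with $0<\gamma\le2$; this includes hard spheres. Let $0\le f_0(v)\le1$ be nonzero, have finite mass and energy, and not be the indicator of a ball. Then the conservative solution of the homogeneous equation satisfies $H(f(t)|M_{f_0})=O(t^{-N})$ for every $N$.*

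To my knowledge, Theorem 2 gives the first unconditional relaxation rate for large data for (1.1). The constants come partly from compactness and are not explicit. I do not prove relaxation for (W), and the inhomogeneous hard-sphere problem is not treated.

### 1.4 Method

The main obstacle is that fast particles might collide with each other often enough to carry energy to infinity. Section 4 bounds the number of such encounters. At small spatial scales we use the commutator method of Jabin, Lin and Tadmor [12] (see also [2]). At large scales we use a two-particle functional in the spirit of Bony's one-dimensional functional [4], together with a lattice-point count. The exclusion principle lets us discard the resonant directions of the torus.

Section 5 shows that fast particles must meet slow ones. A Povzner-type argument then shows that every moment grows at most linearly in time. This is slow enough for Theorem 3 to give relaxation.

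## 2. Proof of Theorem 3

Let $\Theta=\{\pi/3\le\theta\le2\pi/3\}$. For fixed $v$ and $\sigma$, the map $v_*\mapsto v'$ is injective on $\{\theta>0\}$, with Jacobian $2^{-d}(1-\cos\theta)$. Hence, for $g\ge0$,
$$\iint_{\theta\ge\theta_0}g(v')\,d\sigma dv_*+\iint_{\theta\le\pi-\theta_0}g(v'_*)\,d\sigma dv_*\le C_{\theta_0}\int g.\tag{2.1}$$
On $\Theta$ we have $|v'-v_*|,|v'_*-v_*|\ge|z|/2$. Therefore
$$\theta\in\Theta,\quad |v_*|\le|v|/6\quad\Longrightarrow\quad |v|/4\le|v'|,|v'_*|\le2|v|.\tag{2.2}$$

**Lemma 5 (compactness).** *Suppose $0\le f_j\le1$, $\sup_j\int\langle v\rangle^2f_j<\infty$, and $Y(f_j)\to0$ a.e. Then a subsequence converges in $L^1$ to zero, to a Fermi–Dirac distribution, or to the indicator of a ball.*

*Proof.* We drop the index $j$. For $\omega\in\mathbb S^{d-1}$ and $y,y_*\perp\omega$, consider the collision
$$v=y+s\omega,\quad v_*=y_*+t\omega,\quad v'=y+t\omega,\quad v'_*=y_*+s\omega.$$
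This is the usual $\omega$-representation, so $A^+-A^-\to0$ a.e. in these variables too.

Put $a(y)=f(y+s\omega)-f(y+t\omega)$. Then
$$A^-=\big(f'(1-f)+a(y)\big)\big(f'_*(1-f_*)-a(y_*)\big),$$
so $a(y)_+\,a(y_*)_-\le|A^+-A^-|$. Integrating over $|y|,|y_*|\le R$ gives
$$\Big(\int|a|\Big)^2=\Big(\int a\Big)^2+4\int a_+\int a_-\le\Big(\int a\Big)^2+4\iint|A^+-A^-|.\tag{2.3}$$

Let $\mathcal Rf(\omega,s)=\int_{\omega^\perp}f(y+s\omega)\,dy$. By the Fourier slice theorem,
$$\iint|\mathcal Rf(\omega,s+h)-\mathcal Rf(\omega,s)|^2\,ds\,d\omega\lesssim h\int|\hat f(\xi)|^2|\xi|^{2-d}d\xi\lesssim h\big(\|f\|_1^2+\|f\|_2^2\big).$$
Take the square root of (2.3) with $t=s+h$. Integrate over $|s|\le R$, and average over $\omega$ and $h\in(0,h_0)$, where $h_0\le1$. The mass outside $B_{R-1}$ is $O(R^{-2})$, so bounded convergence gives
$$\limsup_j\|f_j-f_j*\pi_{h_0}\|_1\lesssim R^{-2}+(Rh_0)^{1/2}.$$
Here $\pi_{h_0}\in L^1$ is the probability density of $h\omega$.

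The right side can be made arbitrarily small. For fixed $h_0$, the sequence $f_j*\pi_{h_0}$ is precompact in $L^1$. Hence so is $f_j$. Any limit satisfies $Y=0$, and (L1) applies. ∎

Write $f=\sin^2\alpha$ and $M=\sin^2\alpha^0$, with angles in $[0,\pi/2]$, and set $h=\sin(\alpha-\alpha^0)$. Then
$$f-M=h\sin(\alpha+\alpha^0)=2h\sqrt{M(1-M)}+O(h^2),\qquad h^2\le|f-M|.\tag{2.4}$$
For $s\in[0,1]$ and $t\in(0,1]$,
$$s\log(s/t)-s+t\lesssim(1+|\log t|)(\sqrt s-\sqrt t)^2,$$
as one sees by separating $s\le4t$ from $s>4t$. Applying this to $(f,M)$ and $(1-f,1-M)$ gives
$$H(f|M)\lesssim\|\langle v\rangle h\|_2^2\le\int\langle v\rangle^2|f-M|,\tag{2.5}$$
locally uniformly in the parameters of $M$.

Suppose Theorem 3 fails. Then there are $f_j$ with $U_{f_j}\in\mathcal K$ and $H(f_j|M_{f_j})>j\,\mathcal D(f_j)$. By (2.5), $\mathcal D(f_j)\to0$. We pass to subsequences freely.

**Step 1: no energy escapes.** Fix $R_1$ with $\int_{B_{R_1}}f_j\ge c>0$ for all $j$. We have
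$$ff_*(1-f'-f'_*)\le A^-\le2Y^2+2f'f'_*.$$
Multiply by $|v|^2b$ and integrate over $|v|>R\ge6R_1$, $|v_*|\le R_1$, $\theta\in\Theta$. By (2.1), (2.2) and the pre/post-collisional change of variables,
$$(c'-CR^{-2})\int_{|v|>R}|v|^2f_j\lesssim\mathcal D(f_j)+R^{-2}.$$
Together with Lemma 5, this shows that $f_j$ converges in $L^1(\langle v\rangle^2dv)$. The limit has moments in $\mathcal K$, so it is a Fermi–Dirac distribution $M_\infty$. The parameters of $M_{f_j}$ converge to those of $M_\infty$.

Let $h^j$ be associated with the pair $(f_j,M_{f_j})$, and put $\delta_j=\|\langle v\rangle h^j\|_2$. By (2.5),
$$0<\delta_j\to0,\qquad\mathcal D(f_j)=o(\delta_j^2).$$

**Step 2: linearization.** Use subscripts $1,2,3,4$ for evaluation at $v,v_*,v',v'_*$, and write $M=M_{f_j}$, $h=h^j$. Then
$$Y=\sin\alpha_3\sin\alpha_4\cos\alpha_1\cos\alpha_2-\sin\alpha_1\sin\alpha_2\cos\alpha_3\cos\alpha_4.$$
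Write each factor as its value at $\alpha^0$ plus an increment of size $O(|h_i|)$, and expand. The terms with no increment cancel. The terms with exactly one increment sum to
$$\mathsf L_jh=c_3h_3+c_4h_4-c_1h_1-c_2h_2,\qquad c_i^2=\frac{M_1M_2(1-M_3)(1-M_4)}{M_i(1-M_i)}.$$
The numbers $c_1^2,c_2^2,c_3^2,c_4^2$ are comparable to $M_2,M_1,M_4,M_3$, respectively.

Up to the collision symmetries, each remaining term is $O(|h_1h_2|)$ or $O(|h_1h_3|\sqrt{M_2})$. For the first type, $\iiint|z|^2h_1^2h_2^2\lesssim\delta_j^4$. For the second, use $|h|\le1$ on $\{\theta<\theta_0\}$ and (2.1) elsewhere:
$$\iiint|z|^2h_1^2h_3^2M_2\lesssim\delta_j^2\big(\theta_0^{d-1}+C_{\theta_0}\delta_j^2\big).$$
Since $\theta_0$ is arbitrary, both integrals are $o(\delta_j^2)$. Thus $u^j=h^j/\delta_j$ satisfies
$$\|\langle v\rangle u^j\|_2=1,\qquad\iiint|z|^2\,b\,(\mathsf L_ju^j)^2\to0.\tag{2.6}$$

**Step 3: contradiction.** Let $u$ be a weak limit of $u^j$. By (2.6), the function $u/\sqrt{M_\infty(1-M_\infty)}$ is a measurable collision invariant. It therefore lies in the span of the components of $\psi$ [7]. By (2.4) and the equality of the moments of $f_j$ and $M_{f_j}$,
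$$\int u\sqrt{M_\infty(1-M_\infty)}\,\psi\,dv=0.$$
Hence $u=0$.

Integrate $b\,\mathsf L_ju^j$ over $\Omega_v=\{(v_*,\sigma):|v_*|\le2,\ |z|\ge1,\ \theta\in\Theta\}$. Since $\int_{\Omega_v}bc_1\ge c>0$ uniformly in $v$,
$$|u^j(v)|\lesssim\int_{\Omega_v}b\,|\mathsf L_ju^j|+\Big|\int_{\Omega_v}b\,(c_3u_3^j+c_4u_4^j-c_2u_2^j)\Big|.$$
The first term tends to zero in $L^2(\langle v\rangle^2dv)$ by (2.6), because $\langle v\rangle\lesssim|z|$ on $\Omega_v$. The second term is $O(e^{-c|v|^2})$ by (2.1) and (2.2). For each fixed $v$ it tends to zero, by (2.1), the weak convergence $u^j\rightharpoonup0$, and the uniform convergence of the $c_i$ on $\Omega_v$.

Dominated convergence gives $\|\langle v\rangle u^j\|_2\to0$, contradicting (2.6). ∎

## 3. Local existence and uniqueness

From now on $d=3$. Put
$$Q^+(g,h)=\iint Bg'h'_*\,d\sigma dv_*,\qquad\nu(v)=\int|v-w|^\gamma f(w)\,dw,\qquad e_j=\int\langle v\rangle^jf\,dv.$$
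For both classes of kernels, $\int B\,d\sigma\lesssim|z|^\gamma$. In case (W) more is true. Let $\kappa=\min(|v'-v|,|v'_*-v|)$ be the momentum transfer. Then $B\lesssim|z|\langle\kappa\rangle^{-4}$, so
$$\int B\,(1+\kappa)\,d\sigma\lesssim|z|^{-1}\int_0^\infty\langle s\rangle^{-3}s\,ds\lesssim|z|^{-1}.\tag{3.1}$$

**Lemma 6.** *For $q\ge4$ and $0\le f\le1$,*
$$\|Q^+(g,h)\|_{(q)}\lesssim\|g\|_{(q)}\|h\|_{(4)}+\|g\|_{(4)}\|h\|_{(q)},\tag{3.2}$$
$$\langle v\rangle^qQ^+(f,f)\lesssim1+e_{3q}.\tag{3.3}$$
*In case (S), also $Q^+(f,f)\lesssim\nu$, and hence $I+J\lesssim\nu$.*

*Proof.* We use Carleman's representation, with $v'=v+a$ and $v'_*=v+y$:
$$\iint F\,d\sigma dv_*=4\int_{\mathbb R^3}\frac{da}{|a|}\int_{y\perp a}\frac F{|z|}\,dy,\qquad|z|^2=|a|^2+|y|^2.$$

For the last assertion, restrict by symmetry to $|y|\le|a|$ and use $f'_*\le1$. This gives $Q^+\lesssim\nu$.

For either class of kernels, the same argument bounds the part $|z|\le1$ of $Q^+(f,f)$ by
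$$C\int_{|w-v|\le1}|w-v|^\gamma f(w)\,dw\lesssim\Big(\int_{|w-v|\le1}f\Big)^{1/3}.$$
This is acceptable in (3.3). The part $|z|\le1$ of (3.2) is immediate.

On $|z|\ge1$ we have $B/|z|\lesssim\langle a\rangle^{-1}+\langle y\rangle^{-1}$. For (3.2), assume by symmetry that $|v'_*|\ge|v'|$, so that $|v'_*|\ge|v|/\sqrt2$. The integral of $\langle v'_*\rangle^{-q}B/|z|$ over this part of the plane is
$$\lesssim\langle a\rangle^{-1}\langle v\rangle^{2-q}+\langle v\rangle^{1-q}.$$
Conclude using $\int\langle w\rangle^{-4}|v-w|^{-i}dw\lesssim\langle v\rangle^{-i}$ for $i=1,2$.

For (3.3), assume instead that $|v'_*|\le|v'|$. The plane integral is then $O(|v'|^2)$, and the contribution is
$$\lesssim\int f(w)\langle w\rangle^{q+2}|v-w|^{-1}dw\lesssim e_{q+2}+e_{2q+4}^{1/2}.\qquad∎$$

**Existence.** In $Q$, replace $f$ by its truncation to $[0,1]$. By (3.2), the resulting operator is locally Lipschitz for $\|\cdot\|_{(4)}$, so Picard iteration gives a local solution. The operator is nonnegative where $f\le0$ and nonpositive where $f\ge1$. Hence $0\le f\le1$. Estimate (3.2), applied to the iterates, propagates every $\|\cdot\|_{(q)}$.

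We obtain a solution on a maximal interval $[0,T_*)$ with all these norms locally bounded. If $T_*<\infty$, then $\|f(t)\|_{(4)}$ is unbounded. Rapid decay justifies the conservation laws.

We exclude the two stationary cases from now on, and put $\mathcal H(t)=\int H(f(t)|M)\,dx$. The H-theorem reads
$$\mathcal H(t_1)+\int_{t_0}^{t_1}\!\!\int D(f)\,dxdt\le\mathcal H(t_0)<\infty.\tag{3.4}$$
It follows in the usual way by testing with $\log\frac{f+\delta M}{1-f+\delta}$ and applying Fatou's lemma as $\delta\to0$.

**Uniqueness.** Let $g$ be any solution with datum $f_0$ and $\|g(t)\|_1\le\|f_0\|_1$. Put $h=f-g$. The mass condition gives $\|h\|_1\le2\|h_+\|_1$, a standard reduction. We have
$$Q(f)-Q(g)=-h\,(I[g]+J[g])+(1-f)(I[f]-I[g])-f\,(J[f]-J[g]).$$
Also $(f'f'_*-g'g'_*)_+\le|h'|f'_*+f'|h'_*|$. So on $\{h>0\}$, the difference $Q(f)-Q(g)$ is at most
$$\iint B\Big(|h'|f'_*+f'|h'_*|+f'f'_*|h_*|+f|h_*|+ff_*(|h'|+|h'_*|)\Big)d\sigma dv_*.$$
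By the collision symmetries, the integral of this expression is
$$\lesssim\big(\|\nu\|_\infty+\|Q^+(f,f)\|_\infty\big)\|h\|_1.$$
Gronwall's lemma gives $g=f$ on $[0,T_*)$.

## 4. Encounters between fast particles

Fix a time interval $[t_0,t_1]$ of length $T$. Time integrals are taken over this interval. **No constant in Sections 4 and 5 depends on the interval.**

### 4.1 Transport estimates

Let $(\partial_t+v\cdot\nabla_x)g=G$, where $g$ and $G$ are real, bounded and rapidly decaying in $v$. Write
$$\hat g(t,\ell,\zeta)=\iint e^{-2\pi i\ell\cdot x-i\zeta\cdot v}g\,dxdv.$$
The next lemma is a rescaled form of the commutator estimate of [12].

**Lemma 7.** *For $1<p\le2$, uniformly in $r>0$,*
$$\int\sum_{\ell\in\mathbb Z^3}|\ell|\int\frac{r\,|\hat g|^2}{\langle r\zeta\rangle^3}\,d\zeta\,dt\lesssim_p\|g(t_0)\|_2^2+\int\|g\|_{p'}\|G\|_p\,dt.$$

*Proof.* Let $m=\frac\ell{|\ell|}\cdot\frac{r\zeta}{\langle r\zeta\rangle}$, with $m=0$ at $\ell=0$. This is a sum of products of Riesz transforms in $x$ with dilated Mikhlin multipliers in $v$. It is therefore bounded on $L^{p'}$, uniformly in $r$.

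We have $\partial_t\hat g=2\pi\ell\cdot\nabla_\zeta\hat g+\hat G$. Hence
$$\frac d{dt}\sum_\ell\int m|\hat g|^2=-2\pi\sum_\ell\int(\ell\cdot\nabla_\zeta m)|\hat g|^2+O(\|g\|_{p'}\|G\|_p).$$
Moreover $\ell\cdot\nabla_\zeta m\ge|\ell|\,r\langle r\zeta\rangle^{-3}$. Integrate in time, using $|m|\le1$ and $\frac d{dt}\|g\|_2^2\le2\|g\|_{p'}\|G\|_p$. The computation is justified one frequency $\ell$ at a time. ∎

Now assume also that $0\le g\le1$ and $\sup_t\|g(t)\|_1\le\mu$. Put
$$L=\int\|g\|_1\,dt,\qquad F=\|g(t_0)\|_1+\int\big(\|G\|_1+\|g\|_{p'}\|G\|_p\big)dt.\tag{4.1}$$
Fix a smooth radial function $0\le\phi\le1$, equal to $1$ on $\{1\le|u|\le2\}$ and supported in $\{\frac12\le|u|\le4\}$. The number of encounters at relative speed about $r$ is measured by
$$E_r=\iiiint\phi\Big(\frac{v-w}r\Big)g(t,x,v)\,g(t,x,w)\,dv\,dw\,dx\,dt.$$

**Proposition 8.** *For $r>0$ and $K\ge1$,*
$$E_r\lesssim\frac{r^2}KF+\min(r^3,K^3\mu)\,L.\tag{4.2}$$
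*If also $n\ge1$ and $K^{-2}\le\eta\le\frac1{60}$, then*
$$E_r\lesssim\Big(\frac{r^2}K+\frac{K^2n\mu}r\Big)F+\Big(\frac{r^3\eta}{n^3}+\frac{n\mu}\eta\Big)L.\tag{4.3}$$

*Proof.* **Small spatial scales.** Let $\chi$ be a smooth even probability density supported in the unit ball. Let $\chi_K$ be the periodization of $K^3\chi(K\,\cdot)$. Define $E_r^K$ by replacing the second factor $g$ in $E_r$ by $\chi_K*_xg$.

We have $|1-\hat\chi_K(\ell)|\lesssim|\ell|/K$ and $r^3|\hat\phi(r\zeta)|\lesssim r^3\langle r\zeta\rangle^{-3}$. Plancherel's theorem and Lemma 7 therefore give
$$|E_r-E_r^K|\lesssim r^2F/K.$$
The bounds $\chi_K*g\le1$ and $\int\chi_K*g\,dw\lesssim K^3\mu$ now prove (4.2). To prove (4.3), we estimate $E_r^K$ more carefully.

**Resonant directions.** Put $\delta=1/K$ and $\Lambda=\eta K^2\ge1$. For $\omega\in\mathbb S^2$ consider the cylinder
$$\mathcal C_\omega=\{y:\ |y\cdot\omega|\le3\Lambda,\ \ |y-(y\cdot\omega)\omega|\le2\delta\}.$$
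Call $\omega$ *bad* if $\mathcal C_\omega$ contains at least $5n$ points of $\mathbb Z^3$, and *good* otherwise. We claim that the bad directions have measure $O(\eta/n^3)$.

The cylinder is convex and symmetric, with volume $24\pi\eta<4/3$. Three independent lattice vectors and their negatives span an octahedron of volume at least $4/3$. So the lattice points in a bad cylinder span a line or a plane.

In the first case, $nm\in\mathcal C_\omega$ for some $m\in\mathbb Z^3\setminus\{0\}$. Then $|m|\lesssim\Lambda/n$, and $\pm\omega$ lies within angle $O(\delta/(n|m|))$ of $m$. These directions have measure
$$\lesssim\sum_{0<|m|\lesssim\Lambda/n}\frac{\delta^2}{n^2|m|^2}\lesssim\frac\eta{n^3}.$$

In the second case, the plane is $m^\perp$ for a primitive $m\in\mathbb Z^3$. The lattice $\mathbb Z^3\cap m^\perp$ has covolume $|m|$. Triangulating the convex hull of the lattice points shows that
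$$\operatorname{area}(\mathcal C_\omega\cap m^\perp)\ge(5n-2)|m|/2\ge n|m|.$$
On the other hand, this area is $\lesssim\min(\Lambda\delta,\ \delta^2|m|/|m\cdot\omega|)$. Thus $|m|\lesssim\Lambda\delta/n$ and $|m\cdot\omega|\lesssim\delta^2/n$. These directions have measure
$$\lesssim\sum_{0<|m|\lesssim\Lambda\delta/n}\frac{\delta^2}{n|m|}\lesssim\frac{\eta^2}{n^3}.$$
This proves the claim. Since $\chi_K*g\le1$, the pairs for which $v-w$ has a bad direction contribute $O(r^3\eta n^{-3}L)$ to $E_r^K$.

**Good directions.** Consider the lattice points within distance $\delta$ of a segment of length $\Lambda$ and direction $\omega$. Their differences lie in $\mathcal C_\omega$. For good $\omega$ it follows that
$$\int_0^\Lambda\chi_K(x+s\omega)\,ds\lesssim K^2n\qquad\text{for every }x.$$
Define $a(x,\omega)=\int_0^\Lambda(1-s/\Lambda)\chi_K(x+s\omega)\,ds$. Integration by parts in $s$ gives
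$$0\le a\lesssim K^2n,\qquad\chi_K\le-\omega\cdot\nabla_xa+Cn/\eta.\tag{4.4}$$
With $u=v-w$ and $\omega=u/|u|$, set
$$\mathcal B(t)=\iiiint_{\omega\ \mathrm{good}}\frac{\phi(u/r)}{|u|}\,a(x-y,\omega)\,g(t,x,v)\,g(t,y,w)\,dx\,dy\,dv\,dw.$$
Then $0\le\mathcal B(t)\lesssim K^2nr^{-1}\mu\|g(t)\|_1$. The transport equation gives
$$\mathcal B'=\iiiint_{\omega\ \mathrm{good}}\phi(u/r)\,(\omega\cdot\nabla a)\,g\,g+O\big(K^2nr^{-1}\mu\|G\|_1\big).$$
Integrate in time and use (4.4). The good directions contribute $O(K^2nr^{-1}\mu F+n\eta^{-1}\mu L)$ to $E_r^K$. This proves (4.3). ∎

### 4.2 Application to the solution

Let $t_1<T_*$. The letters $V,W$ range over $1,2,4,\dots$. Define
$$m_k(t)=\iint\langle v\rangle^kf\,dxdv,\qquad\mathcal L_k=\int m_k\,dt,$$
$$\mathcal N_k=\iiiint_{|v_*|\le|v|}\langle v\rangle^k|z|^\gamma ff_*\,dv\,dv_*\,dx\,dt.$$
These quantities are finite. Bounded velocities contribute $O(T)$ to $\mathcal L_k$ and $\mathcal N_k$. So for $X=\mathcal L$ or $\mathcal N$, $i'<i$ and $\delta>0$,
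$$X_{i'}\le\delta X_i+C_\delta T.\tag{4.5}$$

Fix a small $\varepsilon>0$ and take $p=1+\varepsilon/6$. Let $g_V=f\mathbf 1_{\langle v\rangle\ge V}$ and $\mu_V(t)=\|g_V(t)\|_1$. Let $L_V,F_V$ be the quantities (4.1) for $g_V$. Conservation of energy gives
$$\mu_V\lesssim V^{-2},\qquad\sum_VV^iL_V\lesssim\mathcal L_i+T\quad(i\in\mathbb R).$$
We claim that
$$\sum_VV^iF_V\lesssim m_i(t_0)+\mathcal N_{i+\varepsilon}+\mathcal L_{i-3}+T\qquad(i>0).\tag{4.6}$$

To see this, write $Q=\sum_WQ_W$, where $Q_W$ contains the collisions with $W\le(1+|v|^2+|v_*|^2)^{1/2}<2W$. Then
$$\|Q_W\|_\infty\lesssim W^3,\qquad\sum_WW^i\int\|Q_W\|_1\,dt\lesssim\mathcal N_i.$$
Only the terms $W\ge V$ enter the equation for $g_V$. Since $g_V\le1$,
$$\|g_V\|_{p'}\|Q_W\|_p\lesssim(W^{-3}\mu_V)^{1/p'}(W^\varepsilon\|Q_W\|_1)^{1/p}\le W^{-3}\mu_V+W^\varepsilon\|Q_W\|_1.$$
Summing over $W\ge V$, and then over $V$, proves (4.6).

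Finally, fix $\phi_0\in C_c^\infty(B_4)$ with $0\le\phi_0\le1$ and $\phi_0=1$ on $B_2$. Put
$$\rho_V(t,x)=\int g_V\,\phi_0(v/V)\,dv.$$
Then $\int_{V\le\langle v\rangle<2V}f\,dv\le\rho_V\lesssim V^3$.

## 5. Moments for soft potentials

**Proposition 9.** *Under (S), for every $k>2$ we have $m_k(t)\le C_k(1+t)$ on $[0,T_*)$.*

Fix
$$\beta=\min\Big(\frac1{24},\,-\frac{\gamma}2-\frac14\Big)>0,\qquad\varepsilon=\frac1{10}\min(\beta,\,2+\gamma).$$

### Step 1. Pairs of comparable speeds

For any fixed $C_0$,
$$\iiiint_{|z|\le C_0V}g_V(v)\,g_V(v_*)\lesssim V^{1/2+\varepsilon}F_V+V^{-\varepsilon}L_V,\tag{5.1}$$
$$\iiiint_{|z|\le C_0V}|z|^\gamma g_V(v)\,g_V(v_*)\lesssim V^{-\beta}F_V+V^{-1/2-\beta}L_V.\tag{5.2}$$
The integrals are over $t,x,v,v_*$. For bounded $V$ these estimates follow from $g_V\le1$. For large $V$ we sum Proposition 8 over $r\in2^{\mathbb Z}$, with $\mu=CV^{-2}$.

For $r\le r_0:=V^{1/24}$, use (4.2) with $K=V^{1/8}$. Since $-2<\gamma<0$,
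$$\sum_{r\le r_0}r^\gamma E_r\lesssim\frac{r_0^{2+\gamma}}KF_V+(K^3\mu)^{1+\gamma/3}L_V\lesssim V^{-1/24}F_V+V^{-13/24}L_V.$$
This suffices for (5.2). After multiplication by $r_0^2$, it also suffices for (5.1).

For $r_0<r\le C_0V$, use (4.3) with
$$K=rV^{1/2},\qquad n=V^{1/2+\varepsilon},\qquad\eta=r^{-3/2}V^{2\varepsilon}.$$
These choices are admissible for large $V$, and give
$$E_r\lesssim rV^{-1/2+\varepsilon}F_V+(r/V)^{3/2}V^{-\varepsilon}L_V.$$
Summing over $r$ proves (5.1). In the sum with weight $r^\gamma$, the coefficient of $F_V$ is $O(V^{\varepsilon+\max(-1/2,\,\gamma+1/2)}\log V)$. The coefficient of $L_V$ is $O(V^{\max(-3/2,\,\gamma)}\log V)$. Since $\gamma+\frac12\le-2\beta$, this proves (5.2).

### Step 2. A Povzner estimate

Let $k>2$ or $k=2-\varepsilon$. Put $s=\operatorname{sgn}(k-2)$ and
$$\Delta=\langle v'\rangle^k+\langle v'_*\rangle^k-\langle v\rangle^k-\langle v_*\rangle^k.$$
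The weak form of the equation gives
$$m_k'(t)=\int_{\mathbb T^3}\iiint_{|v_*|\le|v|}B\,ff_*(1-f')(1-f'_*)\,\Delta .$$

Call a pair *separated* if $\langle v_*\rangle\le c_k|v|$, where $c_k<1/6$ will be small. Let $\mathcal P_i$ be the part of $\mathcal N_i$ coming from separated pairs. It also satisfies (4.5).

As $c_k\to0$, uniformly over separated pairs,
$$\Delta/\langle v\rangle^k=\cos^k(\theta/2)+\sin^k(\theta/2)-1+o(1).$$
The main term, multiplied by $s$, is nonpositive everywhere and at most $-c$ on $\Theta$. Hence
$$s\Delta\,(1-f')(1-f'_*)\le\langle v\rangle^k\big(o(1)-c\,\mathbf 1_\Theta\,(1-f'-f'_*)\big).$$
Fix $c_k$ so small that the terms without $f',f'_*$ contribute at most $-c'\mathcal P_k$. For the terms with $f'+f'_*$, use $f_*\le1$, (2.1) and (2.2). At each $(t,x)$ they contribute
$$\lesssim\int\langle v\rangle^{k+\gamma}f(v)\int_{|v|/4\le|w|\le2|v|}f(w)\,dw\,dv.$$

For non-separated pairs, $\langle v_*\rangle\asymp\langle v\rangle$. Also $|\Delta|\lesssim\langle v\rangle^{k-2}|z|^2$: this follows from Taylor's formula if $|z|\le\langle v\rangle/2$, and is trivial otherwise. Since $\gamma>-2$, we get $|z|^\gamma|\Delta|\lesssim\langle v\rangle^{k+\gamma}$.

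Both error terms involve pairs of comparable speeds, so (5.1) applies:
$$s\big(m_k(t_1)-m_k(t_0)\big)+c'\mathcal P_k\le C\big(\mathcal F+\mathcal L_{k+\gamma-\varepsilon}+T\big),\qquad\mathcal F:=\sum_VV^{k+\gamma+1/2+\varepsilon}F_V.\tag{5.3}$$

To bound $\mathcal F$, let $\frac12\le i\le k$. By (5.2) and (4.6),
$$\mathcal N_i\lesssim\mathcal P_i+\mathcal N_{i-\beta+\varepsilon}+m_k(t_0)+\mathcal L_{i-1/2-\beta}+T.$$
The second term on the right is absorbed using (4.5), so
$$\mathcal N_i\lesssim\mathcal P_i+m_k(t_0)+\mathcal L_{i-1/2-\beta}+T.\tag{5.4}$$
Take $i=k+\gamma+\frac12+2\varepsilon$, which lies in $(\frac12,k)$. Then (4.6) and (5.4) give
$$\mathcal F\lesssim\mathcal P_i+m_k(t_0)+\mathcal L_{k+\gamma-\varepsilon}+T.\tag{5.5}$$
Insert this in (5.3) and absorb $\mathcal P_i$, using $i<k$. We obtain
$$s\big(m_k(t_1)-m_k(t_0)\big)+c\,\mathcal P_k\le C\big(m_k(t_0)+\mathcal L_{k+\gamma-\varepsilon}+T\big).\tag{5.6}$$

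### Step 3. A uniform bound on the collision frequency

Take $k=2-\varepsilon$ and $T\le1$. All moments appearing in (5.6) are then bounded by the conservation laws. So $\mathcal P_k\lesssim1$, and (5.4) gives $\mathcal N_{2-\varepsilon}\lesssim1$. By (4.6), $F_V\lesssim V^{-2+2\varepsilon}$. By (5.1),
$$\iint\rho_V^2\,dxdt\lesssim V^{-3/2+3\varepsilon}.$$
Since $\rho_V\lesssim V^3$, for $p_0\ge2$ we get
$$\iint(V^\gamma\rho_V)^{p_0}\,dxdt\lesssim V^{p_0\gamma+3(p_0-2)-3/2+3\varepsilon}.$$
At $p_0=3$ the exponent is $3(\gamma+\frac12+\varepsilon)<0$. Hence, for some $p_0>3$, the function $\bar\nu=1+\sum_VV^\gamma\rho_V$ satisfies
$$\|\bar\nu\|_{L^{p_0}([t_0,t_1]\times\mathbb T^3)}\le C\qquad\text{whenever }t_1-t_0\le1.\tag{5.7}$$
By Lemma 6, $I+J\le C_R\,\bar\nu$ for $|v|\le R$.

### Step 4. Slow particles are present everywhere

**Lemma 10.** *Given $c_1,C_1>0$, there is $a_0\in(0,1)$ with the following property. If $0\le f(v)\le1$, $e_0\ge c_1$, $e_2\le C_1$ and $D(f)\le a_0$, then $I[f]\ge a_0$ on some ball of radius $a_0$ contained in $B_{1/a_0}$.*

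*Proof.* Suppose not, and take a counterexample $f_j$ for each $a_0=1/j$. By Lemma 5, a subsequence converges in $L^1$ to a nonzero equilibrium $f_\infty$. As in [18, Lemma 2.5], consider a truncated gain rate:
$$\tilde I[f]=\iint_\Theta\langle z\rangle^\gamma\,b\,f'f'_*(1-f_*)\,d\sigma dv_*\le I[f].$$
By (2.1), $\sup_v|\tilde I[f]-\tilde I[g]|\lesssim\|f-g\|_1$. Since $\tilde I$ commutes with translations, $\tilde I[f_\infty]$ is continuous.

If $f_\infty$ is a Fermi–Dirac distribution, $\tilde I[f_\infty]$ is positive everywhere. If $f_\infty$ is the indicator of a ball of radius $R$, it is positive at the centre: consider $R<|z|<2R/\sqrt3$. In either case the uniform convergence $\tilde I[f_j]\to\tilde I[f_\infty]$ gives a contradiction. ∎

**Lemma 11.** *There are constants $R_0,c,N_0>0$ with the following property. For all but at most $N_0$ of the intervals $[i,i+1]\subset[0,T_*)$, $i\in\mathbb N$, the bound*
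$$\int_{|v|\le R_0}f(\tau,x,v)\,dv\ge c\quad\text{for a.e. }x\tag{5.8}$$
*holds on a set of times $\tau\in[i,i+1]$ of measure at least $\frac12$.*

*Proof.* Since $f\le1$, we have $e_0^{5/3}\lesssim e_2$. By the conservation laws and the inequalities of Hölder and Chebyshev, there are $c_1,C_1,c_2>0$ such that, at every time,
$$|\{x:\ e_0\ge c_1,\ e_2\le C_1\}|\ge c_2.$$
Take $a_0$ from Lemma 10, and put $R_0=1/a_0$ and $S=2/a_0$. Discard those $i$ for which
$$i<S+1\qquad\text{or}\qquad\int_{i-S-1}^{i+1}\!\int D(f)\,dxdt>a_0c_2/2.$$
By (3.4), the number of discarded $i$ is bounded.

Fix a remaining $i$, a time $\tau\in[i,i+1]$, and $x\in\mathbb T^3$. Lemma 10 applies at a set of points $(\tau-s,y)$, with $s\in[S,S+1]$, of measure at least $c_2/2$. The velocities leading from $y$ to $x$ in time $s$ form the set $(x-y+\mathbb Z^3)/s$. Since $sa_0\ge2$, every ball of radius $a_0$ contains $\gtrsim(sa_0)^3$ of them. The change of variables $y=x-sv$ therefore gives
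$$\big|\{(s,v)\in[S,S+1]\times B_{R_0}:\ I(\tau-s,x-sv,v)\ge a_0\}\big|\ge c_3>0.\tag{5.9}$$

The same change of variables and Hölder's inequality give
$$\int_{B_{R_0}}\int_0^{S+1}\bar\nu(\tau-s,x-sv)\,ds\,dv\lesssim Z(\tau):=\int_0^{S+1}s^{-3/p_0}\|\bar\nu(\tau-s)\|_{L^{p_0}_x}\,ds.$$
Because $p_0>3$, (5.7) implies $\int_i^{i+1}Z\,d\tau\lesssim1$. So $Z(\tau)\le C$ for at least half of the times $\tau$, and this set of times does not depend on $x$.

For such $\tau$, Chebyshev's inequality gives $\int_0^{S+1}\bar\nu(\tau-s,x-sv)\,ds\le C'$ for all $v\in B_{R_0}$ outside a set of measure $c_3/2$. For these $v$, Duhamel's formula for $(\partial_t+v\cdot\nabla_x)f=I-(I+J)f$ yields
$$f(\tau,x,v)\ge c\int_S^{S+1}I(\tau-s,x-sv,v)\,ds.$$
Integrating in $v$ and using (5.9) proves (5.8). ∎

### Step 5. Proof of Proposition 9

Take $k>2$ and $[t_0,t_1]=[0,T]$. Both the supremum and the total variation of $\mu_V$ on $[0,T]$ are at most $F_V$.

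On each non-exceptional unit interval, $\int\mu_V\,dt$ is at most twice its integral over the times satisfying (5.8), plus the oscillation of $\mu_V$ on that interval. The exceptional intervals and the final incomplete interval contribute $O(F_V)$. Hence
$$L_V\lesssim F_V+\iiiint_{|v_*|\le R_0}g_V(v)\,f(v_*).$$
For large $V$, the pairs in this integral are separated and satisfy $|z|\asymp\langle v\rangle$. Multiply by $V^{k+\gamma}$, sum over $V$, and use (5.5):
$$\mathcal L_{k+\gamma}\lesssim\mathcal P_k+\mathcal F+T\lesssim\mathcal P_k+m_k(0)+\mathcal L_{k+\gamma-\varepsilon}+T.$$
Combining this with (5.6) gives
$$m_k(T)+\mathcal L_{k+\gamma}\lesssim m_k(0)+\mathcal L_{k+\gamma-\varepsilon}+T.$$
The middle term on the right is absorbed by (4.5). ∎

## 6. Moments for the weak-coupling kernel

**Proposition 12.** *Under (W), every $m_k$ is bounded on $[0,T_0)$ for each finite $T_0\le T_*$.*

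*Proof.* The moment $m_2$ is conserved. We assume that $m_j$ is bounded for some $j\ge2$, so that $\mu_V\lesssim V^{-j}$, and we bound $m_{j+1}$. We work on $[0,T]$ with $T<T_0$ and take $\varepsilon=1/40$. Constants may now depend on $T_0$.

Let $|v_*|\le|v|$, and define $\Delta$ as in Section 5 with $k=j+1$. Each outgoing velocity is within distance $\kappa$ of an incoming one. So $\min(|v'|,|v'_*|)\ge|v_*|-\kappa$. Since $\langle v\rangle^{j+1}$ is a convex increasing function of $|v|^2$, conservation of energy gives
$$\Delta\le C\langle v\rangle^{j-1}\big(|v_*|^2-\min(|v'|^2,|v'_*|^2)\big)_+\lesssim\kappa\langle v\rangle^j.$$
By (3.1),
$$m_{j+1}(T)\le m_{j+1}(0)+C\mathcal N_j.\tag{6.1}$$

Split $\mathcal N_j$ according to $V\le\langle v\rangle<2V$ and $W\le\langle v_*\rangle<2W$, where $W\le V$. There are three cases.

*Case $W>V/4$.* Apply (4.2) to $g_W$ with $K=\langle r\rangle W^{1/6}$. This gives
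$$\sum_{r\lesssim W}r^{-1}E_r\lesssim W^{-1/7}F_W+W^{1/2}L_W.$$
These pairs contribute $\lesssim\sum_WW^{j-1/7}F_W+\mathcal L_{j+1}$.

*Case $W\le V/4$ and $W\le V^{2/3}$.* Here $|z|\ge V/2$, and $\sum_W\rho_W\lesssim V^2$. These pairs contribute $\lesssim\mathcal L_{j+1}$.

*Case $V^{2/3}<W\le V/4$.* Lemma 7 with $r=V$, and Cauchy–Schwarz in $\zeta$, give
$$\int\sum_\ell|\ell|\,|\hat\rho_V(t,\ell)|^2\,dt\lesssim V^2F_V.$$
The same holds for $W$. Splitting $\rho_W$ into $\chi_K*\rho_W$ and the remainder, we obtain
$$\iint\rho_V\rho_W\,dxdt\lesssim K^3W^{-j}L_V+K^{-1}VW(F_VF_W)^{1/2}.$$
Choose $K=V^{5/8}W^{j/3}$. Then
$$V^{j-1}\iint\rho_V\rho_W\lesssim V^{j+7/8}L_V+V^{j/2-5/8}\,W^{1-5j/6}\,\big(V^jF_V\cdot W^jF_W\big)^{1/2}.$$
Since $W>V^{2/3}$ and $j\ge2$, the last prefactor is at most $V^{1/24-j/18}\le V^{-5/72}$.

Summing the three cases and using (4.6),
$$\mathcal N_j\lesssim\mathcal L_{j+1}+\sum_VV^{j-1/20}F_V\lesssim1+\mathcal L_{j+1}+\mathcal N_{j-1/40}.$$
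Absorb the last term by (4.5). Then (6.1) becomes $m_{j+1}(T)\lesssim1+\int_0^Tm_{j+1}\,dt$, and Gronwall's lemma completes the induction. ∎

## 7. Pointwise bounds and proof of Theorem 1

For periodic $h\ge0$ and $\tau>0$, Hölder's inequality and a change of variables on each unit cube give
$$\int\langle v\rangle^{-4}h(x-\tau v)\,dv\lesssim(1+\tau^{-3/4})\|h\|_{L^4(\mathbb T^3)}.$$
Hölder's inequality and $f\le1$ also give $e_i^4\lesssim e_{4i+12}$.

Along characteristics,
$$f(t,x,v)\le f_0(x-tv,v)+\int_0^tQ^+(f,f)(s,x-(t-s)v,v)\,ds.\tag{7.1}$$
Multiply by $\langle v\rangle^j$, use (3.3) with $q=j+4$, and integrate in $v$. We obtain
$$\|e_j(t)\|_{L^\infty_x}\lesssim1+\int_0^t\big(1+(t-s)^{-3/4}\big)\big(1+m_{12j+60}(s)\big)^{1/4}ds.$$
Using (3.3) in (7.1) once more,
$$\|f(t)\|_{(q)}\lesssim1+\int_0^t\big(1+\|e_{3q}(s)\|_{L^\infty_x}\big)ds.$$
By Propositions 9 and 12, these norms cannot blow up in finite time. Thus $T_*=\infty$. Together with Section 3, this proves Theorem 1. ∎

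In case (S), Proposition 9 gives the stronger bound
$$\|f(t)\|_{(q)}\le C_q(1+t)^3\qquad\text{for every }q.\tag{7.2}$$
The next section uses the fact that the exponent $3$ does not depend on $q$.

## 8. Relaxation

**Proof of Theorem 2.** Let $T$ be large, $t\in[T,2T]$ and $R=T^{1/34}$. We write $O(T^{-\infty})$ for a quantity that is $O(T^{-N})$ for every $N$. By (7.2), for every $q$,
$$\langle v\rangle^q(f+M)=O(T^{-\infty})\qquad\text{uniformly on }|v|\ge R/2.\tag{8.1}$$
Since $|z|^2\le R^4|z|^\gamma$ for $|z|\le R$, and $Y^2\le ff_*+f'f'_*$, it follows that
$$\mathcal D(f)\le R^4D(f)+O(T^{-\infty}),\qquad\nu\lesssim1+e_0\lesssim R^3.$$

*A bound at each point.* We claim that, for a.e. $(t,x)$,
$$H(f|M)\lesssim\mathcal D(f)+|U_f-\bar U|^2.\tag{8.2}$$
Let $\mathcal K\subset\mathcal U$ be a closed ball centred at $\bar U$. If $U_f\in\mathcal K$, use the identity $H(f|M)=H(f|M_f)+H(M_f|M)$. Theorem 3 bounds the first term. The second is $O(|U_f-\bar U|^2)$, since $M_f$ depends smoothly on $U_f$. If $U_f\notin\mathcal K$, then (2.5) gives
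$$H(f|M)\lesssim1+|U_f|\lesssim|U_f-\bar U|^2.$$
This proves (8.2), including at points of vacuum or saturation.

*The macroscopic fields.* Apply Lemma 7 with $r=1$ and $p=2$ to
$$g=(f-M)\mathbf 1_{|v|\le R},\qquad G=Q(f)\mathbf 1_{|v|\le R}.$$
Pinsker's inequality for two-point distributions gives $\|g\|_2^2\le\|f-M\|_2^2\le\mathcal H$. By Cauchy–Schwarz and Lemma 6,
$$|Q(f)|^2\lesssim\nu\iint BY^2\,d\sigma dv_*,\qquad\text{so}\qquad\|G\|_2^2\lesssim R^3\int D(f)\,dx.$$

The function $U_f-\bar U$ has zero spatial mean. By (8.1), it equals $\int g\,\psi\,\phi_0(v/R)\,dv+O(T^{-\infty})$. Also $\|\psi\,\phi_0(\cdot/R)\|_{H^{3/2}}^2\lesssim R^7$. Put $X=\int_T^{2T}\mathcal H\,dt$. Lemma 7 and (3.4) give
$$\int_T^{2T}\|U_f-\bar U\|_{L^2_x}^2\,dt\lesssim R^7\big(\mathcal H(T)+R^{3/2}X^{1/2}\mathcal H(T)^{1/2}\big)+O(T^{-\infty}).$$

*Conclusion.* Integrate (8.2) over $[T,2T]\times\mathbb T^3$, and use (3.4) and Young's inequality. This gives
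$$X\lesssim R^{17}\mathcal H(T)+O(T^{-\infty}).$$
Since $\mathcal H$ is nonincreasing, $T\,\mathcal H(2T)\le X$. Therefore
$$\mathcal H(2T)\le CT^{-1/2}\,\mathcal H(T)+O(T^{-\infty}).\tag{8.3}$$

Fix $N$. By (8.3), the sequence $a_i=2^{iN}\mathcal H(2^i)$ satisfies $a_{i+1}\le\frac12a_i+C_N$ for large $i$. So it is bounded, and $\mathcal H(t)=O(t^{-N})$.

Thus $\|f(t)-M\|_2$ decays faster than any power of $t$. Interpolation with (7.2) gives the same conclusion in every polynomially weighted $L^p$ with $1\le p<\infty$. ∎

**Proof of Corollary 4.** By An and Park [1] (see also [16] for $\gamma\le1$), the conservative solution exists, is unique and satisfies the entropy identity. All its moments are bounded uniformly for $t\ge1$.

Let $t\in[T,2T]$ and $R=T^{1/4}$. Splitting $\mathcal D$ at $|z|=R$ and applying Theorem 3 gives
$$H(f|M_{f_0})\lesssim\mathcal D(f)\le R^2D(f)+O(T^{-\infty}).$$
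Integrating over $[T,2T]$ gives (8.3), and the same iteration concludes. ∎
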